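# Private Selection at the Price of the VC Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

The exponential mechanism privately selects a near-best member of a finite class $C$ from $O(\log|C|)$ examples. Tracing attacks on data with independent attributes show that this price is sometimes necessary. Without privacy, $O(\mathrm{VC}(C))$ examples suffice, and this can be far smaller.

We show that for **every** class $C$, if the data come from an unknown product distribution or an unknown Gaussian, then $\tilde O(\mathrm{VC}(C))$ examples suffice under approximate differential privacy. The class size enters only through $\log\log|C|$, and the dimension enters at most logarithmically. The bound holds for proper agnostic learning. It extends to mixtures and to distributions of bounded total correlation.

Combining the algorithm with a tracing attack answers a question of Alon, Hanneke, Holzman and Moran. For every fixed margin, any total class that extends the large-margin halfspaces in $\mathbb R^d$ has VC dimension $d^{\Omega(1)}$.

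## 1. Introduction

An algorithm $\mathcal A$ is *$(\varepsilon,\delta)$-private* if
$$\Pr[\mathcal A(S)\in O]\le e^\varepsilon\Pr[\mathcal A(S')\in O]+\delta$$
for all events $O$ and all datasets $S,S'$ that differ in one example.

Let $C$ be a finite class of measurable Boolean functions on $X$, and let $\mathcal P$ be a family of distributions on $X$. We say that $\mathcal A$ *privately learns $C$ over $\mathcal P$ from $n$ examples* if two conditions hold.

- It is $(\varepsilon,\delta)$-private on all inputs.
- Let $D$ be any distribution on $X\times\{0,1\}$ whose marginal on $X$ lies in $\mathcal P$. Given $n$ independent examples from $D$, with probability at least $1-\beta$ it outputs $h\in C$ with $\mathrm{err}_D(h)\le\min_{g\in C}\mathrm{err}_D(g)+\alpha$.

When all labels are $1$, this is *private selection*: find a query in $C$ whose mean is nearly largest.

### 1.1 What was known

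In this subsection, accuracy and $\varepsilon$ are constant, and dependence on $\delta$ is suppressed.

The exponential mechanism uses $O(\log|C|)$ examples [MT07, KLNRS08]. Bafna and Ullman [BU17], and then Steinke and Ullman [SU17], showed that the logarithmic price of selection is necessary for choosing the largest of $d$ binary attributes. Their proofs are tracing attacks on product distributions. Bafna and Ullman asked which distributional assumptions bypass such lower bounds.

For $d$ attributes, the VC dimension is itself about $\log d$. So these results do not say whether privacy costs $\log|C|$ or $\mathrm{VC}(C)$. Nissim, Stemmer and Tsfadia [NST26] pose this as an open problem for distribution-free learning.

The other general upper bound is $O(\mathrm{Ldim}\cdot\log\mathrm{Ldim})$ in terms of the Littlestone dimension, due to Moran and Yan [MY26]. Stemmer and Tsfadia [ST26] showed that it is tight even for classes of VC dimension two. For a class of constant VC dimension on $\{0,1\}^d$, both $\log|C|$ and $\mathrm{Ldim}$ can be of order $d$.

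VC-type bounds are known given public samples from the marginal [BNS15, ABM19], or a *known* measure that dominates it [HRS20]. For an unknown product or Gaussian marginal, one can first estimate it or sample from it privately [KLSU19, RSSS21]. The known algorithms for those tasks use $d^{\Omega(1)}$ examples. We know of no earlier bound for general classes that avoids a polynomial dependence on one of $\log|C|$, $\mathrm{Ldim}$ and $d$, even for product distributions.

### 1.2 Results

Throughout, $|C|\ge2$, $v=\mathrm{VC}(C)$, $\alpha,\beta,\delta\in(0,\frac12]$ and $\varepsilon\in(0,1]$. Put
$$n_0=\frac{v+\ln(1/\beta)}{\alpha^2},\qquad \Lambda=\ln\frac{\ln|C|}{\alpha\beta\varepsilon}.$$
Here $n_0$ is the usual non-private sample size.

**Theorem 1.** *Every finite class $C$ can be privately learned over each of the following families.*

**(a)** *All product distributions on $\Sigma^d$, where $|\Sigma|=q\ge2$, with*
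$$n=O\Big(n_0+\frac{v\Lambda\ln(dq)+\ln(1/\delta)}{\alpha\varepsilon}\Big).$$

**(b)** *All Gaussians on $\mathbb R^d$, with arbitrary mean and covariance, with*
$$n=O\Big(n_0+\Big(\Lambda^2+\frac1\alpha\Big)\frac{v\Lambda+\ln(1/\delta)}{\varepsilon}\Big).$$

**(c)** *All distributions $P$ on $\Sigma^d$ with total correlation $\mathrm{KL}(P\,\|\,P_1\otimes\dots\otimes P_d)\le B$, where the $P_i$ are the marginals. The bound is that of (a), with $\Lambda$ replaced by $\Lambda+(B+1)/\alpha$.*

**(d)** *All mixtures of $k$ product distributions, or of $k$ Gaussians, with*
$$n=O(n_0)+\frac{k\,(v+\ln(1/\delta))}{\alpha\varepsilon}\cdot\mathrm{poly}(\Lambda,\ln k,\ln(dq)).$$
*For Gaussians there is no dependence on $dq$.*

On $\{0,1\}^d$, Sauer's lemma gives $\ln|C|=O(vd)$. So for constant $v,\alpha,\beta,\varepsilon$, part (a) uses $O(\log^2d+\log(1/\delta))$ examples, where the earlier general bounds give $d^{\Omega(1)}$.

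For constant $\varepsilon$, parts (a) and (b) are optimal up to logarithmic factors in the worst case over classes. Indeed, agnostically learning all Boolean functions on $v$ equally likely cells needs $\Omega(v/\alpha^2)$ examples even without privacy.

Theorem 1 also turns tracing attacks into lower bounds on VC dimension. A class $H\subseteq\{0,1\}^{S^{d-1}}$ *disambiguates margin-$\gamma$ halfspaces* if, for every unit vector $w$ and finite $Y\subset S^{d-1}$, some $h\in H$ satisfies, for all $y\in Y$,
$$\langle w,y\rangle\ge\gamma\Rightarrow h(y)=1,\qquad \langle w,y\rangle\le-\gamma\Rightarrow h(y)=0 .$$
Margin-$\gamma$ halfspaces are learnable from $O(1/\gamma^2)$ examples in any dimension. Alon, Hanneke, Holzman and Moran [AHHM21] asked whether classical VC theory can explain this: is there a disambiguation whose VC dimension depends only on $\gamma$?

Blondal et al. [BHHLT25] showed that the Littlestone dimension must grow with $d$. See [CMW25] for a topological approach to the VC question. We know of no earlier lower bound on the VC dimension that grows with $d$.

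**Theorem 2.** *For every $\gamma\in(0,1)$ there is $c_\gamma>0$ such that, for all large $d$, every disambiguation $H$ of margin-$\gamma$ halfspaces on $S^{d-1}$ satisfies*
$$\mathrm{VC}(H)\ge c_\gamma\, d^{1/3}/\ln^2d .$$
*If $\gamma<1/3$, then $\mathrm{VC}(H)\ge c_\gamma\sqrt d/\ln^3d$.*

**Limitations.** Privacy in Theorem 1 is unconditional, but accuracy needs the assumption on the marginal. The distribution-free question of [NST26] remains open. The algorithm enumerates $C$, and we make no claim of computational efficiency.

### 1.3 The idea

Order $C$ at random. We show that, with high probability, some near-optimal $h^*$ is at distance at least $\tau\approx\alpha\beta/\ln|C|$ from every earlier concept. If the data witness all these distances many times, then $h^*$ can be released by a stability argument. Witnessing events of probability $\tau$ with real examples costs about $1/\tau$ examples, which gives no gain.

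But the witnesses need not be real examples, and they need no labels. From just two samples of a product distribution, we generate $M=\exp(O(\log(dq)\log(1/\tau)))$ synthetic points that hit any fixed event of probability $\tau$ with constant probability. By Sauer's lemma, the cost of using $M$ points is only about $v\log M$.

The random order is an instance of correlated sampling, used for private learning in [GKM21]. The last step of the algorithm is a variant of the choosing mechanism [BNS13]. The inequality for product measures is a form of reverse hypercontractivity (compare [MOS13]), and we prove it directly. Recombining coordinates of samples also appears in sample amplification [AGSV20].

## 2. Standard facts

**(F1) Sauer's lemma.** A class of VC dimension $v$ induces at most $(m+1)^v$ patterns on $m$ points. Consequently, its pairwise symmetric differences form a class of VC dimension $O(v)$.

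**(F2) The VC inequality** [DGL96, Theorem 12.5]. Suppose a family of events induces at most $N$ patterns on any $b$ points. On $b$ independent samples, the probability that some event has empirical frequency more than $t$ away from its probability is at most $8Ne^{-bt^2/32}$.

**(F3) Uniform convergence** [Tal94]. With $O(n_0)$ examples, with probability at least $1-\beta/4$, every $h\in C$ has empirical error within $\alpha/16$ of its true error.

**(F4) Haussler's packing bound** [Hau95]. For any probability measure $\mu$, an $\eta$-separated subset in $L^1(\mu)$ of a class of VC dimension at most $v$ has size at most $e(v+1)(2e/\eta)^v$.

**(F5) Gaussian hypercontractivity and the log-Sobolev inequality** [Gro75]. If $g,g'$ are $\rho$-correlated standard Gaussian vectors and $\Pr[g\in E]=p$, then $\Pr[g,g'\in E]\le p^{2/(1+|\rho|)}$. For smooth $f>0$, under the standard Gaussian measure,
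$$\mathbb E[f\ln f]-\mathbb Ef\,\ln\mathbb Ef\le\tfrac12\mathbb E\big[|\nabla f|^2/f\big].$$

**(F6) Concentration on the sphere** [Led01]. Let $\mu$ be uniform on $S^{d-1}$. There is an absolute $c_0>0$ such that Borel sets $A,A'$ at Euclidean distance at least $t$ satisfy $\min\{\mu(A),\mu(A')\}\le2e^{-c_0t^2d}$.

## 3. From extrapolation to private learning

**Definition.** An *$(s,M)$-extrapolator* is a randomized map $Z:X^s\to X^M$. It *works for $P$ at scale $\tau$* if there is a distribution $P'\ll P$ with $\mathrm{TV}(P,P')\le\alpha/16$ such that, for every measurable $E$ with $P'(E)\ge\tau$,
$$\Pr_{x\sim P^s}[\text{some point of }Z(x)\text{ lies in }E]\ge\tfrac14 .$$
The map $Z$ must not depend on $P$. The distribution $P'$ is used only in the analysis.

From now on, fix
$$\lambda=\frac{16}{\alpha}\ln\frac{8|C|}{\beta},\qquad \tau=\frac{\beta}{16\lambda}.$$
Note that $\ln(1/\tau)=O(\Lambda)$.

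**Theorem 3.** *Suppose one $(s,M)$-extrapolator works at scale $\tau$ for every $P\in\mathcal P$. Then $C$ can be privately learned over $\mathcal P$ with*
$$n=O\Big(n_0+\Big(s+\frac1\alpha\Big)\frac{v\ln(2vM/\varepsilon)+\ln(1/(\beta\delta))}{\varepsilon}\Big).$$

### 3.1 The algorithm

Choose an integer $b$ such that, with $N=(bM+1)^v$,
$$b\ge\frac{2048}{\varepsilon}\ln\frac{32N}{\varepsilon\delta\beta}.\tag{1}$$
The right side grows only logarithmically in $b$, so we may take
$$b=O\big(\varepsilon^{-1}\big(v\ln(2vM/\varepsilon)+\ln(1/(\beta\delta))\big)\big).$$
Take $n\ge\max\{bs,\,b/\alpha\}$, and large enough for (F3). This gives the stated bound on $n$. Put $W=4N/(\varepsilon\delta)$.

1. Draw independent rate-one exponential variables $(E_h)_{h\in C}$. Say that $g$ *precedes* $h$ if $E_g<E_h$.
2. Split the first $bs$ examples into $b$ groups of size $s$. Apply the extrapolator independently to the unlabeled points of each group, obtaining $Z_1,\dots,Z_b\in X^M$.
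3. For each $h\in C$, let
$$\mathrm{depth}(h)=\min_{g\text{ preceding }h}\#\{j: g\text{ and }h\text{ disagree at some point of }Z_j\}.$$
The first concept in the order has depth $b$.
4. Let $\mathrm{reg}(h)$ be the number of mistakes of $h$ on all $n$ examples, minus the least number of mistakes made by any concept. Put
$$u(h)=\min\Big\{\mathrm{depth}(h),\ \frac{\alpha n}4-\frac{\mathrm{reg}(h)}2\Big\}.$$
5. Give $h$ weight $e^{\varepsilon u(h)/2}$ if $u(h)>0$, and weight $0$ otherwise. Give a failure symbol $\bot$ weight $W$. Sample an outcome proportionally to its weight. If the outcome is $\bot$, output a fixed member of $C$.

### 3.2 Privacy

Fix the variables $E_h$ and the extrapolator's coins. They are independent of the data, so it suffices to prove privacy for each fixing.

Changing one example changes at most one $Z_j$. So every depth changes by at most $1$. Every value $\mathrm{reg}(h)$ changes by at most $2$. Hence every $u(h)$ changes by at most $1$.

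If $u(h)>0$, then $h$ is the first concept with its pattern on the $bM$ synthetic points. By (F1), at most $N$ concepts have positive weight.

Let $w,w'$ be the weights on two neighboring datasets, with totals $T,T'$. The concepts with $0<u(h)\le1$ have total $w$-weight at most $Ne^{\varepsilon/2}\le2N$. Every other concept satisfies $w(h)\le e^{\varepsilon/2}w'(h)$. The same holds with the datasets exchanged, so
$$T'\le W+2N+e^{\varepsilon/2}(T-W)\le e^{\varepsilon/2}T.$$
The last step uses $(e^{\varepsilon/2}-1)W\ge\varepsilon W/2\ge2N$. Therefore, for every set $O$ of outcomes,
$$\frac{w(O)}T\le\frac{e^{\varepsilon/2}w'(O)+2N}{T}\le e^\varepsilon\frac{w'(O)}{T'}+\frac{2N}W\le e^\varepsilon\frac{w'(O)}{T'}+\delta .$$

### 3.3 Accuracy

Let $D$ have marginal $P\in\mathcal P$, and let $P'$ be as in the definition. Let $\mathrm{err}'$ denote error when the marginal is replaced by $P'$ and the conditional law of the label is unchanged. Then
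$$|\mathrm{err}'(h)-\mathrm{err}_D(h)|\le\alpha/16,\qquad|\mathrm{err}'(g)-\mathrm{err}'(h)|\le P'(g\ne h).$$

**Lemma 4 (isolation).** *With probability at least $1-\beta/4$ over the $E_h$, there is $h^*\in C$ such that*

1. *$\mathrm{err}'(h^*)\le\min_g\mathrm{err}'(g)+\alpha/16$, and*
2. *every $g$ preceding $h^*$ has $P'(g\ne h^*)\ge\tau$.*

*Proof.* Let $r_h=e^{-\lambda\,\mathrm{err}'(h)}$, $r=\sum_hr_h$ and $Y_h=E_h/r_h$. The $Y_h$ are independent exponentials with rates $r_h$. Let $h^*$ minimize $Y_h$. Then $\Pr[h^*=h]=r_h/r$ and $\mathbb EY_{h^*}=1/r$. So property 1 fails with probability at most $|C|e^{-\lambda\alpha/16}=\beta/8$.

If $g$ violates property 2, then $E_g<E_{h^*}$ and $r_g\ge e^{-\lambda\tau}r_{h^*}$. Hence $Y_g<e^{\lambda\tau}Y_{h^*}$.

Condition on $h^*$ and on $Y_{h^*}=y$. By memorylessness, $Y_g-y$ is exponential with rate $r_g$ for each $g\neq h^*$. So the probability that some $g\ne h^*$ has $Y_g<e^{\lambda\tau}y$ is at most $ry(e^{\lambda\tau}-1)$. Averaging gives $e^{\lambda\tau}-1\le2\lambda\tau=\beta/8$. ∎

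Fix values $E_h$ for which the lemma's conclusion holds. This fixes $h^*$ independently of the data.

**The depth of $h^*$.** For $g\in C$, let $A_g\subseteq X^M$ be the set of tuples containing a point where $g\ne h^*$. By (F1), these sets induce at most $N$ patterns on any $b$ tuples. The tuples $Z_j$ are independent and identically distributed, and $\Pr[Z_j\in A_g]\ge1/4$ whenever $g$ precedes $h^*$. By (F2) with $t=1/8$, and by (1),
$$\mathrm{depth}(h^*)\ge b/8$$
except with probability $8Ne^{-b/2048}\le\beta/4$.

**The regret of $h^*$.** Assume the event in (F3), which fails with probability at most $\beta/4$. We have $\mathrm{err}_D(h^*)\le\min_g\mathrm{err}_D(g)+3\alpha/16$, so $\mathrm{reg}(h^*)\le5\alpha n/16$.

**The output.** By these two bounds, $n\ge b/\alpha$ and (1),
$$u(h^*)\ge\min\Big\{\frac b8,\frac{3\alpha n}{32}\Big\}\ge\frac{3b}{32}\ge\frac2\varepsilon\ln\frac{4W}\beta .$$
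So $\bot$ is drawn with probability at most $We^{-\varepsilon u(h^*)/2}\le\beta/4$.

Any other outcome $h$ has $u(h)>0$, and hence $\mathrm{reg}(h)<\alpha n/2$. Its excess error is at most $\alpha/2+\alpha/8<\alpha$. The four failure probabilities sum to at most $\beta$. This proves Theorem 3. ∎

## 4. Extrapolators

### 4.1 Product distributions and bounded total correlation

For $a,a'\in\Sigma$, define a measure on $\Sigma$ by
$$\kappa_{a,a'}(z)=\tfrac12\mathbf 1[z=a]+\tfrac12\mathbf 1[z=a']+\frac1{dq}.$$
For strings $x,x'$ of equal length, let $\kappa_{x,x'}=\bigotimes_i\kappa_{x_i,x_i'}$. On $\Sigma^d$ this measure has total mass $(1+1/d)^d\le e$. Let $\nu_{x,x'}$ be its normalization.

A sample from $\nu_{x,x'}$ copies each coordinate from a random one of the two parents, except that with probability $1/(d+1)$ it uses a uniform symbol. Our extrapolator outputs $M$ independent samples from $\nu_{x,x'}$.

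Let $L=\lceil12\ln(dq)\rceil$. Then $L\ge8$ and $(8/9)^L\le1/(dq)$.

**Lemma 5.** *Let $Q$ be any product distribution on $\Sigma^d$, and let $x,x'\sim Q$ be independent. For every $E\subseteq\Sigma^d$ with $Q(E)>0$,*
$$\mathbb E\big[\kappa_{x,x'}(E)^{-1/L}\big]\le\frac1{Q(E)} .$$

*Proof.* For $F:\Sigma^j\to(0,\infty)$ and $x,x'\in\Sigma^j$, write
$$\|F\|_{x,x'}=\Big(\sum_z\kappa_{x,x'}(z)F(z)^L\Big)^{1/L}.$$
Keeping $d$ and $L$ fixed, we prove by induction on $j$ that, under every product distribution on $\Sigma^j$,
$$\mathbb E\,\frac1{\|F\|_{x,x'}}\le\frac1{\mathbb EF}.\tag{2}$$
The lemma follows by taking $j=d$ and $F=\mathbf 1_E+\xi$, and letting $\xi\downarrow0$.

*Base case $j=1$.* Let $F_{\max}=\max_zF(z)$ and $\tilde F=\max\{F,\frac89F_{\max}\}$. Rescale so that $\mathbb E\tilde F=1$. Then $\mathbb EF\le1$, so it suffices to bound the left side of (2) by $1$.

Let $A=\tilde F(x)$ and $A'=\tilde F(x')$. Since $\tilde F^L\le F^L+F_{\max}^L/(dq)$, and power means increase with the exponent,
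$$\|F\|_{x,x'}\ge\Big(\frac{A^L+A'^L}2\Big)^{1/L}\ge\Big(\frac{A^8+A'^8}2\Big)^{1/8}.$$

Write $A=(1+m)(1+t)$ and $A'=(1+m)(1-t)$. The values of $\tilde F$ are within a factor $9/8$ of one another and have mean $1$. So $1+m\in[\frac89,\frac98]$ and $|t|\le\frac1{17}$. For such $t$,
$$\frac{(1+t)^8+(1-t)^8}2\,(1-3t^2)^8\ge(1+28t^2)(1-24t^2)\ge1 .$$
Hence $1/\|F\|_{x,x'}\le(1-3t^2)/(1+m)$.

In the given range of $m$, we have $\frac1{1+m}\le1-m+2m^2$ and $\frac3{1+m}\ge2(1+m)^2$. Thus
$$\frac1{\|F\|_{x,x'}}\le1-m+2\big(m^2-(1+m)^2t^2\big)=1-m+2(A-1)(A'-1).$$
The right side has expectation $1$, because $A$ and $A'$ are independent with mean $1$.

*Inductive step.* For $a\in\Sigma$, put
$$y(a)=\frac1{\|F(a,\cdot)\|_{x_{>1},x'_{>1}}},\qquad G(a)=\mathbb EF(a,\cdot).$$
Then $1/\|F\|_{x,x'}=\Phi(y)$, where
$$\Phi(y)=\Big(\sum_a\kappa_{x_1,x_1'}(a)\,y(a)^{-L}\Big)^{-1/L}.$$
The function $\Phi$ is a positive multiple of a weighted power mean with negative exponent. So it is concave and increasing in each coordinate.

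Condition on $x_1,x_1'$. By induction, $\mathbb Ey(a)\le1/G(a)$. By Jensen's inequality,
$$\mathbb E\Phi(y)\le\Phi(\mathbb Ey)\le\Phi(1/G)=\frac1{\|G\|_{x_1,x_1'}} .$$
Now average over $x_1,x_1'$ and apply the base case to $G$. ∎

**Lemma 6.** *Let $P$ be a distribution on $\Sigma^d$, and let $R\ge1$. Suppose there are a product distribution $Q$ and a set $G$ such that $P(G)\ge1-\alpha/16$ and $P\le RQ$ pointwise on $G$. Then the extrapolator above works for $P$ at scale $\tau$, with*
$$s=2,\qquad M=\big\lceil e\,(16R^3/\tau)^L\big\rceil,\qquad P'=P(\cdot\mid G).$$

*Proof.* Suppose $P'(E)\ge\tau$. Then $Q(E)\ge\tau/(2R)$. Call a pair $(x,x')$ *bad* if $\kappa_{x,x'}(E)\le(\tau/(16R^3))^L$. By Lemma 5 and Markov's inequality, the bad pairs have $Q^2$-probability at most
$$\frac{\tau}{16R^3}\cdot\frac{2R}\tau=\frac1{8R^2}.$$
So their $P^2$-probability is at most $\frac18+2P(G^c)\le\frac14$.

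For any other pair, $\nu_{x,x'}(E)\ge1/M$. Then $M$ samples hit $E$ with probability at least $1-1/e$. Finally, $\frac34(1-1/e)>\frac14$. ∎

**Proof of Theorem 1(a).** Apply Lemma 6 with $Q=P$, $G=\Sigma^d$ and $R=1$. Then $\ln M=O(\Lambda\ln(dq))$. Since $v\le\log_2|C|$, we also have $\ln(2v/\varepsilon)+\ln(1/\beta)=O(\Lambda)$. Now apply Theorem 3. ∎

**Proof of Theorem 1(c).** Let $Q$ be the product of the marginals of $P$. Under $P$, the negative part of $\ln(P/Q)$ has expectation at most $\mathbb E_P[Q/P]\le1$. So its positive part has expectation at most $B+1$.

Take $\ln R=16(B+1)/\alpha$ and $G=\{P\le RQ\}$. Markov's inequality gives $P(G^c)\le\alpha/16$. Lemma 6 applies with $\ln M=O(\ln(dq)(\Lambda+(B+1)/\alpha))$. Now apply Theorem 3. ∎

### 4.2 Gaussians

**Lemma 7.** *Let $\ell=\ln(1/\tau)$, let $s\ge24\ell^2$ be even, and let $M=\lceil1/\tau\rceil$. There is an $(s,M)$-extrapolator that works at scale $\tau$ for every Gaussian $P$, with $P'=P$.*

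*Proof.* Let $c=\sqrt{s-1}/s$. For $\sigma\in\{\pm1\}^{s/2}$, put
$$z(\sigma)=\frac1s\sum_{i=1}^sx_i+c\sum_{j=1}^{s/2}\sigma_j(x_{2j-1}-x_{2j}).$$
Output $z(\sigma)$ for $M$ independent uniform sign vectors $\sigma$.

The coefficients of the $x_i$ sum to $1$, and so do their squares. Hence $z(\sigma)\sim P$ for every $\sigma$. For fixed $\sigma,\sigma'$, the pair $(z(\sigma),z(\sigma'))$ is the image, under one affine map, of two $\rho$-correlated standard Gaussians, where
$$\rho=1/s+2c^2\langle\sigma,\sigma'\rangle .$$

Let $p=P(E)\ge\tau$. By (F5), both points lie in $E$ with probability at most $p^{2-2|\rho|}\le p^2e^{2\ell|\rho|}$. Now average over the signs. Using $c^2\le1/s$, $\ell\ge1$ and $\cosh t\le e^{t^2/2}$,
$$\mathbb Ee^{2\ell|\rho|}\le2e^{2\ell/s}\,\mathbb Ee^{4\ell c^2\langle\sigma,\sigma'\rangle}\le2e^{2\ell/s+4\ell^2/s}\le2e^{1/4}<3 .$$

Let $K$ be the number of output points in $E$. Then $\mathbb EK=Mp\ge1$ and $\mathbb EK^2\le Mp+3M^2p^2\le4(Mp)^2$. So $\Pr[K>0]\ge(\mathbb EK)^2/\mathbb EK^2\ge1/4$. ∎

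Theorem 1(b) follows from Theorem 3 with $s=O(\Lambda^2)$ and $\ln M=O(\Lambda)$.

### 4.3 Mixtures

**Proof of Theorem 1(d).** For product distributions, and for Gaussians, we have an $(s,M)$-extrapolator $Z$ that works with $P'=P$. Take $s'=\lceil128sk/\alpha\rceil$ samples from the mixture, and apply $Z$ independently to each $s$-element subset. This produces at most $M'=M(s')^s$ points.

Define $P'$ by deleting the components of weight below $\alpha/(16k)$ and renormalizing. Then $\mathrm{TV}(P,P')\le\alpha/16$. If $P'(E)\ge\tau$, some remaining component gives $E$ probability at least $\tau$.

The number of samples from that component is binomial with mean at least $8s$. By Chebyshev's inequality, it is at least $2s$ with probability at least $3/4$. In that case, two disjoint subsets give two independent runs of $Z$ on that component. So $E$ is hit with probability at least $\frac34\big(1-(\frac34)^2\big)>\frac14$.

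Apply Theorem 3 with parameters $(s',M')$. ∎

## 5. Tracing attacks give lower bounds on VC dimension

In this section, $d\ge2$, $r\in(0,1]$, $\theta\sim N(0,I_d)$ and $P_\theta=N(\theta,r^2I_d)$.

### 5.1 A tracing bound

The next lemma is a form of the standard tracing argument [BUV14, DSSUV15, KLSU19]. We prove the version we need.

**Lemma 8.** *Let $\mathcal A$ be $(1,d^{-2})$-private with finite range. Let $F=\mathcal A(x_1,\dots,x_n)$, where the $x_i$ are independent samples from $P_\theta$. Then the mutual information satisfies $I(\theta;F)\le8n^2/r^2$.*

*Proof.* Write $x_i=\theta+r\xi_i$. Put $m_i(\theta,F)=\mathbb E[\xi_i\mid\theta,F]$. Fix $i$, and let $a^2=\mathbb E|m_i|^2$. The tracing statistic $T=\langle m_i(\theta,F),\xi_i\rangle$ has $\mathbb ET=a^2$. By Cauchy–Schwarz and Jensen, $\mathbb ET^2\le\mathbb E|\xi_i|^4\le3d^2$.

Let $F'$ be the output when $x_i$ is replaced by a fresh sample from $P_\theta$, and put $T'=\langle m_i(\theta,F'),\xi_i\rangle$. The pair $(\theta,F')$ has the law of $(\theta,F)$ and is independent of $\xi_i$. So $\mathbb E|T'|\le a$.

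Privacy gives $\Pr[T>t]\le e\Pr[T'>t]+d^{-2}$. Integrate this over $t\in[0,d^2]$, and use $\Pr[T>t]\le3d^2/t^2$ for larger $t$. We obtain $a^2\le ea+1+3$, so $a\le4$.

Let $p_f(\theta)=\Pr[F=f\mid\theta]$. Each $p_f$ is either identically zero, or smooth and positive. Differentiating the Gaussian density gives
$$\nabla\ln p_f(\theta)=\frac1r\sum_im_i(\theta,f).$$
Apply the log-Sobolev inequality (F5) to each nonzero $p_f$, and sum over $f$:
$$I(\theta;F)\le\tfrac12\mathbb E|\nabla\ln p_F(\theta)|^2\le\frac{(4n)^2}{2r^2}.\qquad\blacksquare$$

Combined with Theorem 1, this gives a statement that does not mention privacy. A family of very small sets that captures most Gaussian clouds must have large VC dimension.

**Lemma 9.** *Let $\mathcal F$ be a family of at most $e^{d^2}$ Borel subsets of $\mathbb R^d$, with VC dimension at most $v$, where $v\ge1$. Suppose that*

1. *every $F\in\mathcal F$ has measure at most $e^{-\sigma}$ under $N(0,(1+r^2)I_d)$, and*
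2. *with probability at least $3/4$ over $\theta$, some $F\in\mathcal F$ has $P_\theta(F)\ge3/4$.*

*Then $\sigma=O(v^2\ln^6d/r^2)$.*

*Proof.* Run the learner of Theorem 1(b) for $\mathcal F$, with all labels $1$, $\alpha=\beta=1/4$, $\varepsilon=1$ and $\delta=d^{-2}$. (If $|\mathcal F|=1$, output its only member.) Here $\Lambda=O(\ln d)$, so $n=O(v\ln^3d)$.

By assumption 2, the output $F\in\mathcal F$ satisfies $P_\theta(F)\ge1/2$ with probability at least $9/16$. If $\theta$ and $F$ were independent, this event would have probability at most $2e^{-\sigma}$, by assumption 1 and Markov's inequality. Data processing for relative entropy therefore gives
$$I(\theta;F)\ge\tfrac12(\sigma-\ln2)-\ln2 .$$
Compare this with Lemma 8. ∎

### 5.2 Proof of Theorem 2

Let $H$ be a disambiguation with finite VC dimension $v$. Clearly $v\ge1$. Constants below may depend on $\gamma$, and $d$ is large. Write $\hat x=x/|x|$. The origin is excluded from all sets defined using $\hat x$.

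**Discretization.** Fix $\gamma'\in(\gamma,1)$, with $\gamma'<1/3$ if $\gamma<1/3$. Let $Y$ be a $\frac{\gamma'-\gamma}2$-net of $S^{d-1}$ of size $e^{O(d)}$, and let $\pi:S^{d-1}\to Y$ be a Borel nearest-point map.

For each $y\in Y$, choose $h_y\in H$ that agrees on $Y$ with the margin-$\gamma$ halfspace of $y$. Define $f_w(x)=h_{\pi(w)}(\pi(x))$. The class $H'=\{f_w\}$ consists of $e^{O(d)}$ Borel functions and has VC dimension at most $v$. Rounding changes inner products by at most $\gamma'-\gamma$, so
$$\langle w,x\rangle\ge\gamma'\Rightarrow f_w(x)=1,\qquad\langle w,x\rangle\le-\gamma'\Rightarrow f_w(x)=0.\tag{3}$$

**Gaussian clouds lie in narrow cones.** With probability $1-o(1)$ we have $|\theta|\ge\sqrt d/2$. By Markov's inequality, $x\sim P_\theta$ satisfies $|x-\theta|\le2r\sqrt d$ with probability at least $3/4$. Since $|\hat x-\hat\theta|\le2|x-\theta|/|\theta|$, for such $\theta$ we get
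$$P_\theta\{x:|\hat x-\hat\theta|\le8r\}\ge3/4.\tag{4}$$

**The case $\gamma<1/3$.** Here take $\theta,x\in\mathbb R^{d-1}$, and use (4) and Lemma 9 in dimension $d-1$. Define unit vectors in $\mathbb R^d$ by
$$\phi(x)=\big(\sqrt{2/3}\,\hat x,\ \sqrt{1/3}\big),\qquad w(\theta)=\big(\sqrt{2/3}\,\hat\theta,\ -\sqrt{1/3}\big).$$
Then $\langle w(\theta),\phi(x)\rangle=(2\langle\hat\theta,\hat x\rangle-1)/3$.

Let $F_\theta=\{x:f_{w(\theta)}(\phi(x))=1\}$ and $\zeta=(1-3\gamma')/2>0$. By (3),
$$\{x:\langle\hat\theta,\hat x\rangle\ge1-\zeta\}\subseteq F_\theta\subseteq\{x:\langle\hat\theta,\hat x\rangle>\zeta\}.$$
The family $\{F_\theta\}$ has size $e^{O(d)}$ and VC dimension at most $v$.

The spherical cap on the right is at distance at least $\zeta$ from the opposite hemisphere. By (F6), assumption 1 of Lemma 9 holds with $\sigma=\Omega(d)$. By (4) with $r=\sqrt\zeta/8$, assumption 2 holds as well. Hence $d=O(v^2\ln^6d)$, as claimed.

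**General $\gamma$.** Let $\mu$ be uniform on $S^{d-1}$. Put $\rho=\sqrt{2(1-\gamma')}$, so that unit vectors within distance $\rho$ have inner product at least $\gamma'$. Put
$$\sigma=\frac{c_0\rho^2d}{40v}.$$
If $\sigma<1$, then $v=\Omega(d)$ and we are done. So assume $\sigma\ge1$.

Take a maximal $e^{-\sigma}$-separated subset of $H'$ in $L^1(\mu)$. By (F4), its size $K$ satisfies $\ln K\le5v\sigma=c_0\rho^2d/8$. By maximality, it has a member $g$ for which the set
$$A=\{w\in S^{d-1}:\mu(f_w\ne g)\le e^{-\sigma}\}$$
has $\mu(A)\ge1/K\ge e^{-c_0\rho^2d/8}$. By (F6) with $t=\rho/2$, all but an $o(1)$ fraction of the sphere lies at distance less than $\rho/2$ from $A$.

Let $\mathcal F$ be the family of sets
$$F_{w,w'}=\{x\in\mathbb R^d:f_w(\hat x)\ne f_{w'}(\hat x)\},\qquad w,w'\in A .$$
It has size $e^{O(d)}$, and VC dimension $O(v)$ by (F1). Each member has measure at most $2e^{-\sigma}$ under any centered spherical Gaussian.

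With probability $1-o(1)$ over $\theta$, there are $w,w'\in A$ with $|w-\hat\theta|\le\rho/2$ and $|w'+\hat\theta|\le\rho/2$. If $|\hat x-\hat\theta|\le\rho/2$, then (3) gives $f_w(\hat x)=1$ and $f_{w'}(\hat x)=0$. So, by (4) with $r=\rho/16$, we have $P_\theta(F_{w,w'})\ge3/4$ with probability $1-o(1)$ over $\theta$.

Lemma 9 now gives $\sigma-\ln2=O(v^2\ln^6d)$. Since $\sigma=\Omega(d/v)$, we conclude that $d=O(v^3\ln^6d)$. ∎
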